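# Segregated configurations involving fractional laplacians: analytic free boundaries and the size of the singular set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider minimal configurations of $k$ segregated densities whose diffusion is the fractional laplacian of any order $s\in(0,1)$. We prove that their common nodal set is a real analytic hypersurface outside an $(n-2)$-rectifiable set of locally finite measure, and that this dimension is attained whenever $k\ge3$. For two densities the singular set has codimension at least three, in contrast with the standard diffusion. This last fact rests on a pointwise gradient bound for homogeneous profiles in the plane.

## 1. Introduction

Strong competition drives diffusing densities into disjoint regions, separated by a free boundary. For the standard laplacian this interface is a smooth hypersurface outside a closed set of dimension at most $n-2$ [CL, TT]. That set is rectifiable and has locally finite measure [Al]. We study the nonlocal counterpart, which arises as $\beta\to+\infty$ in the system
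$$(-\Delta)^su_i=-\beta u_i\sum_{j\ne i}u_j^2,\qquad i=1,\dots,k.$$
Uniform bounds for $s=1/2$ were obtained in [TVZ], and the optimal regularity of the limiting densities for general $s$ was studied in [TZ].

We use the extension of [CS]. Let $a=1-2s$ and $X=(x,z)\in\mathbb R^n\times[0,\infty)$. We write $B_r(x)$ for the half ball centered at $(x,0)$, $\mathcal B_r(x)\subset\mathbb R^n$ for its flat face, and $\partial^+B_r(x)$ for its spherical face. A vector $\mathbf u=(u_1,\dots,u_k)\in H^1(B_1,z^adX)$ is *segregated* if $u_i\ge0$ and $u_i(x,0)u_j(x,0)=0$ a.e. for $i\neq j$.

**Definition 1.1** (Segregated minimal configurations). The class $\mathfrak M(B_1)$ consists of the segregated $\mathbf u\not\equiv0$ which minimize
$$\mathcal E(\mathbf u)=\int_{B_1}z^a|\nabla\mathbf u|^2\,dX$$
among segregated vectors agreeing with $\mathbf u$ near $\partial^+B_1$. We call them *minimizers*, and set $\mathcal N(\mathbf u)=\{x\in\mathcal B_1:\mathbf u(x,0)=0\}$.

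To our knowledge, the best available description of $\mathcal N(\mathbf u)$ is the following theorem of De Silva and Terracini.

**Theorem 1.2** ([DT]). *Let $s=1/2$ and let $\mathbf u\in\mathfrak M(B_1)$ be of class $C^{0,1/2}$. Then $\mathcal N(\mathbf u)$ is a $C^{1,\alpha}$ hypersurface outside a closed set of Hausdorff dimension at most $n-2$, which is locally finite if $n=2$.*

Tortone and Zilio [TZ] point to its extension to other values of $s$ as a natural next step. We carry out this extension and strengthen both conclusions.

**Theorem 1.3** (Structure of the nodal set). *Let $s\in(0,1)$, $n\ge1$, $k\ge2$ and $\mathbf u\in\mathfrak M(B_1)$. Then $\mathbf u\in C^{0,s}_{\rm loc}(B_1)$, and $\mathcal N(\mathbf u)$ is the disjoint union of a relatively open regular part $\Sigma_{\mathbf u}$ and a relatively closed singular part $S_{\mathbf u}$ with the following properties.*

1. *$\Sigma_{\mathbf u}$ is a real analytic hypersurface. Exactly two components meet at each of its points, one from each side.*
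2. *With $d=n-2$, the set $S_{\mathbf u}$ is countably $d$-rectifiable, and for every compact $K\subset\mathcal B_1$*
$$|\{x\in\mathbb R^n:\operatorname{dist}(x,S_{\mathbf u}\cap K)<\tau\}|\le C(\mathbf u,K)\,\tau^{n-d},\qquad 0<\tau<1.$$
*In particular $\mathcal H^d(S_{\mathbf u}\cap K)<\infty$. The set is locally finite if $d=0$ and empty if $d<0$.*
3. *If $k=2$, then (2) holds with $d=n-3$. The same is true for any $k$ if $\mathbf u$ is **bipartite**, meaning that there are signs $\sigma_i=\pm1$ with $\sigma_i\ne\sigma_j$ whenever $u_i$ and $u_j$ meet on $\Sigma_{\mathbf u}$.*
4. *If $k\ge3$ and $n\ge2$, there is a minimizer whose singular set is an $(n-2)$-plane.*

**Remark 1.4.** (a) By [CS], the theorem applies to segregated local minimizers of $\sum_i[u_i]^2_{H^s(\mathbb R^n)}$. Statements (1)–(4) are new also for $s=1/2$.

(b) Statement (3) is a nonlocal effect. For the standard diffusion, the positive and negative parts of $x_1x_2$ form a minimizer with a singular set of codimension two.

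(c) We do not decide whether the dimension $n-3$ in (3) is attained. Nor do we decide whether the triple junction is the only singular homogeneous minimizer in the plane.

The proof has two main ingredients. Set
$$U_\pm(t,z)=\big(\sqrt{t^2+z^2}\pm t\big)^s,\qquad U_\pm(X)=U_\pm(x_n,z).$$
A *flat profile* is a positive multiple of $(U_+,U_-,0,\dots,0)$, up to a rotation in $x$ and a relabeling.

**Theorem 1.5** (Local regularity of the free boundary). *There is $\bar\varepsilon(n,s,k)>0$ with the following property. If $\mathbf u\in\mathfrak M(B_1)$ and $|\mathbf u-(U_+,U_-,0,\dots,0)|\le\bar\varepsilon$ in $B_1$, then in $\mathcal B_{1/2}$ the nodal set is a real analytic graph $x_n=g(x')$. It consists of regular points, with $u_1>0$ above it and $u_2>0$ below it.*

**Theorem 1.6** (Planar profiles). *If $n=2$, every bipartite minimizer which is homogeneous of positive degree is a flat profile.*

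Several ideas come from earlier work.

- The improvement of flatness follows the scheme of [DR, DSS, DT]. We replace its Harnack inequality by a mean value argument.
- The hodograph variables are the domain variations of [DR]; see also [DS]. Analyticity follows from Angenent's parameter trick [An], used for thin obstacles in [KRS]. For the one-phase problem, $C^\infty$ regularity for all $s$ is proved in [BRW, Ly].
- Our stability inequality is of Sternberg–Zumbrun type [SZ]; compare [FR] for the thin one-phase problem. Theorem 1.6 is an analogue of the flatness of planar nonlocal minimal cones [SV], but the argument of [SV] does not apply, because the energy of a singular profile grows faster than $R^2$. We use instead a gradient bound in the spirit of Modica's [Mo], Lemma 6.2, which we believe is new.
- The measure bounds use the method of Naber and Valtorta [NV], adapted to frequency functions in [DMSV, Al].

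Section 2 contains the blow-up analysis. Section 3 treats the linearized problem and Section 4 the improvement of flatness. Theorems 1.5, 1.6 and 1.3 are proved in Sections 5, 6 and 7. The Appendix states the results we quote.

## 2. Segregated minimal configurations

### 2.1. Notations

Let $L_b=\Delta+\frac bz\partial_z$. A solution of $L_av=0$ satisfies the *Neumann condition* on an open part of $\{z=0\}$ if its even extension solves $\operatorname{div}(|z|^a\nabla v)=0$ there. It satisfies the *Dirichlet condition* if its trace vanishes there. Subsolutions also refer to the even extension. By *interior estimates* we mean Theorem A.1.

Write $x=(x',x_n)$, $x_n=r\cos\theta$, $z=r\sin\theta$, and $L=\{r=0\}$. We have $\partial_nU_\pm=\pm sU_\pm/r$. The weights $\omega_\pm=z^a(\partial_nU_\pm)^2$ satisfy
$$\omega_\pm\,dX=\varrho_\pm(\theta)\,dx'\,dr\,d\theta,\qquad\varrho_\pm=s^2\sin\theta\,\big(\cot\tfrac\theta2\big)^{\pm2s}.\tag{2.1}$$

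Let $e\in\mathbb R^n$ be a unit vector, let $w$ have small Lipschitz constant, and define $\tilde v$ by $\tilde v(X+w(X)e)=v(X)$. A change of variables gives
$$\int z^a|\nabla\tilde v|^2=\int z^a\Big[|\nabla v|^2+\big(|\nabla v|^2w_e-2v_e\nabla v\cdot\nabla w\big)+v_e^2\frac{|\nabla w|^2}{1+w_e}\Big].\tag{2.2}$$
For $v=U_\pm$ and $e=e_n$, the middle term times $z^a$ equals $\mp2\omega_\pm w_r/(1\pm\cos\theta)$. By (2.1), for compactly supported $w$,
$$\int z^a\big(|\nabla U_\pm|^2w_n-2\partial_nU_\pm\nabla U_\pm\cdot\nabla w\big)=\pm c_s\int_Lw\,dx',\qquad c_s>0.\tag{2.3}$$

### 2.2. Compactness and blow-up sequences

Let $\mathbf u$ be a minimizer. Each $u_i$ solves $L_au_i=0$ in $\{z>0\}$. The competitors $(u_i-t\varphi)_+$ and $(1+t\varphi)u_i$ show that $u_i$ is a subsolution and that $\int z^a\nabla u_i\cdot\nabla(u_i\varphi)=0$. Radial domain variations give the Pohožaev identity. Set
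$$H(x,r)=r^{-n-a}\int_{\partial^+B_r(x)}z^a|\mathbf u|^2,\qquad N(x,r)=\frac{r^{2s-n}}{H(x,r)}\int_{B_r(x)}z^a|\nabla\mathbf u|^2 .$$
The usual computation (see [TZ, §2]) yields
$$\partial_r\log H=\frac{2N}r,\qquad\partial_rN=\frac2{r^{n+a+1}H}\int_{\partial^+B_r(x)}z^a\big|(X-x)\cdot\nabla\mathbf u-N\mathbf u\big|^2.\tag{2.4}$$
Thus $N(x,0^+)$ exists and is upper semicontinuous. Also $|\mathbf u|^2\le CH(x,r)$ in $B_{r/2}(x)$.

**Lemma 2.1.** *A sequence of minimizers bounded in $H^1(B_1,z^a)$ has a subsequence converging strongly in $H^1_{\rm loc}$. The limit is a minimizer or zero.*

*Proof.* If $\mathbf u,\mathbf v$ are segregated and $0\le\eta\le1$ is Lipschitz, the functions
$$\Big((1-\eta)u_i+\eta v_i-\min\{\eta,1-\eta\}\textstyle\sum_j|u_j-v_j|\Big)_+\tag{2.5}$$
form a segregated vector. It equals $\mathbf u$ where $\eta=0$ and $\mathbf v$ where $\eta=1$. Its gradient is at most $C(|\nabla\mathbf u|+|\nabla\mathbf v|+|\nabla\eta||\mathbf u-\mathbf v|)$.

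Let $\mathbf u^m\rightharpoonup\mathbf u$, and let $\mathbf v$ be segregated and equal to $\mathbf u$ outside $B_R$, $R<1$. Choose a closed shell $\overline{B_{R''}\setminus B_{R'}}$, with $R'>R$, which has mass less than $\varepsilon$ for a weak limit of $z^a|\nabla\mathbf u^m|^2$. Gluing $\mathbf v$ to $\mathbf u^m$ across it by (2.5) gives
$$\limsup_m\int_{B_{R'}}z^a|\nabla\mathbf u^m|^2\le\int_{B_{R'}}z^a|\nabla\mathbf v|^2+C\varepsilon .$$
Lower semicontinuity gives minimality, and the choice $\mathbf v=\mathbf u$ gives strong convergence. ∎

Consider the rescalings $\mathbf u(x_m+r_mX)/\sqrt{H(x_m,r_m)}$, with $x_m$ in a compact set and $r_m\to0$. By (2.4) and Lemma 2.1 they subconverge to an entire minimizer. If $x_m\equiv x$, the limit is a *blow-up*, homogeneous of degree $N(x,0^+)$.

We use the following standard consequences of (2.4). If $N(x,\cdot)$ is constant on an interval, then $\mathbf u$ is homogeneous about $x$. If $\mathbf u$ is homogeneous of degree $\nu$, then $N(x,0^+)\le\nu$ everywhere. Equality holds exactly on a linear subspace, the *spine*, along which $\mathbf u$ is invariant. A blow-up of such a $\mathbf u$ at $x$ is invariant along the spine and along $x$.

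**Lemma 2.2.** *There is $\delta_0>0$ such that, if $N(x_0,0^+)<\delta_0$, then near $x_0$ one component is positive and satisfies the Neumann condition, and the others satisfy the Dirichlet condition.*

*Proof.* We have $N(x,r)<\delta_0$ for $x$ near $x_0$ and all small $r$. By the Poincaré and trace inequalities, there is a constant vector $c$ with $|c|^2\ge H(x,r)/C$ and $r^{-n}\int_{\mathcal B_r(x)}|\mathbf u-c|^2\le C\delta_0H(x,r)$. The trace takes values in the coordinate axes. So, if $\delta_0$ is small, one component $u_i$ is positive on at least two thirds of $\mathcal B_r(x)$.

By continuity the index $i$ does not depend on $(x,r)$. By the Lebesgue density theorem the other traces vanish near $x_0$. Hence $u_i$ minimizes without constraint, and it is positive by Harnack's inequality. ∎

At the remaining points $|\mathbf u|\le Cr^{\delta_0}$ in $B_r(x)$, locally uniformly. So $\mathbf u$ is continuous, and $\mathcal N(\mathbf u)=\{N(\cdot,0^+)\ge\delta_0\}$.

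### 2.3. Homogeneous profiles

**Lemma 2.3.** *Let $\mathbf u$ be a minimizer, homogeneous of degree $\nu>0$. At least two components have nonzero trace, the components with zero trace vanish identically, and $s\le\nu<2s$. If $\nu=s$, or if the spine has dimension at least $n-1$, then $\mathbf u$ is flat.*

*Proof.* If at most one trace were nonzero, some nontrivial component would minimize without constraint. It would then be positive at the origin, which is impossible. Green's formula with $z^{2s}$ on the half sphere gives
$$(2s-\nu)(\nu+n)\int_{\partial^+B_1}z\,u_i=2s\int_{\partial\mathcal B_1}u_i .$$
So $\nu<2s$, and the components with zero trace vanish.

Suppose $\mathbf u$ depends only on $(x_n,z)$. Two different components then occupy the two sides of $L$. Their angular parts are positive eigenfunctions with one Neumann and one Dirichlet endpoint, so they are $c_+U_+$ and $c_-U_-$. By (2.2) and (2.3), minimality forces $c_+=c_-$.

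All positive degrees are at least $\delta_0$, so by Lemma 2.1 there is a least one. Blowing up at its nodal points, we see that a profile of least degree has its spine as nodal set. The complement of the nodal set is disconnected, so the spine has dimension $n-1$. Hence the profile is flat and the least degree is $s$. ∎

It follows that $|\mathbf u|\le Cr^s$ in $B_r(x)$ for $x\in\mathcal N(\mathbf u)$. By interior estimates $\mathbf u\in C^{0,s}_{\rm loc}$, and the convergence in Lemma 2.1 is locally uniform. Moreover $|\mathcal N(\mathbf u)|=0$, since a blow-up at a density point would have zero trace. We define
$$\Sigma_{\mathbf u}=\{x:N(x,0^+)=s\},\qquad S_{\mathbf u}=\{x:N(x,0^+)>s\}.$$

**Lemma 2.4.** *Let $\mathbf u^m\to\mathbf u$ be minimizers, with $u_i\equiv0$. On any compact subset of $\mathcal B_1$, the trace of $u_i^m$ vanishes for large $m$.*

*Proof.* Let $H_i$ be the contribution of the $i$-th component to $H$, and let $h=H_i/H$. We claim that for each $\nu<2s$ there are $\lambda,\varepsilon\in(0,1/2)$ such that every minimizer with $N(0,1)\le\nu$ and $h(0,1)\le\varepsilon$ satisfies $h(0,\lambda)\le h(0,1)$.

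Suppose this fails for a given $\lambda$ along a sequence with $H(0,1)=1$ and $h(0,1)\to0$. The sequence subconverges to a minimizer whose $i$-th component vanishes. The $i$-th components divided by $\sqrt{H_i(0,1)}$ are locally bounded subsolutions. They subconverge weakly in $H^1_{\rm loc}$ to a solution $v$ in $\{z>0\}$. The trace of $v$ vanishes off the limiting nodal set, hence a.e. So $v\le Cz^{2s}$ in $B_{1/2}$, and $H_i(0,\lambda)/H_i(0,1)\le C\lambda^{4s}+o(1)$. Since $H(0,\lambda)\ge\lambda^{2\nu}$, this is a contradiction when $\lambda$ is small.

Now fix $x_0$. By Lemma 2.3 we have $N(x_0,0^+)<2s$ for $\mathbf u$. Hence there are $\nu<2s$ and $r_0>0$ such that $\mathbf u^m$ satisfies $N(x,r_0)\le\nu$ and $h(x,r_0)\le\varepsilon$, for $x$ near $x_0$ and $m$ large. By iteration $h(x,\lambda^jr_0)\le\varepsilon$ for all $j$. But $h(x,0^+)=1$ wherever $u_i^m(x,0)>0$. ∎

## 3. The linearized problem

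We consider pairs $v=(v_+,v_-)$. The *energy space* is the completion of the Lipschitz pairs with $v_+=v_-$ on $L$, for the norm given by $\sum_\pm\int\omega_\pm(v_\pm^2+|\nabla v_\pm|^2)$. The linearized problem is
$$\sum_\pm\int\omega_\pm(\nabla v_\pm-F_\pm)\cdot\nabla\varphi_\pm=0\tag{3.1}$$
for all compactly supported pairs $\varphi$ in this space.

Fix $\alpha=1/4$. For $X\notin L$ let $Q_X$ be the part in $\{z\ge0\}$ of the ball of center $X$ and radius $r(X)/2$, and put
$$|F|_X=\sup_{Q_X}|F|+r(X)^\alpha[F]_{C^\alpha(Q_X)}.$$
Let $\mathcal Y$ be the space of pairs $F$ of complex functions on $\{z\ge0\}\setminus L$ with the following property. There are a number $M$ and, for each $\xi\in L$, a pair $F^\xi$ depending only on $\theta$, such that
$$|F|_X\le M,\qquad|F-F^\xi|_X\le M|X-\xi|^\alpha\qquad\text{for all }X,\xi.\tag{3.2}$$
With the least $M$ as norm, $\mathcal Y$ is a Banach space with $\|FG\|\le2\|F\|\|G\|$. It contains the bounded Lipschitz functions.

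Up to a constant, it suffices to check the second inequality in (3.2) when $|X-\xi|\le4r(X)$. Indeed, let $\xi_1$ be the projection of $X$ on $L$. The quantity $|F^\xi-F^{\xi_1}|_X$ depends only on $\theta(X)$, so it can be estimated at the point above $\xi_1$ with the same angle and with $r=|X-\xi|$.

Fix $\zeta\in C_c^\infty(B_2)$ with $\zeta=1$ on $B_1$.

**Theorem 3.1.** *For $F\in\mathcal Y^{n+1}$ let $v$ solve (3.1) in $B_3$, with $v=0$ on $\partial^+B_3$. Then $TF=\zeta\nabla v$ defines a bounded operator on $\mathcal Y^{n+1}$.*

We first consider one phase. Let $\bar w(x',r)$ denote the mean of $w$ with respect to $\varrho_\pm\,d\theta$, and let $\tilde w=w-\bar w$.

**Lemma 3.2.** *Let $\operatorname{div}(\omega_\pm\nabla w)=0$ in $B_1\setminus L$, with the natural condition on $\{z=0\}$. Then $\bar w$ is harmonic in $(x',r)$. If $f(x',r)=\|\tilde w\|_{L^2(\varrho_\pm d\theta)}$ is at most $1$, then $|\tilde w|+r|\nabla\tilde w|\le Cr^{3/2}$ in $B_{1/2}$.*

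*Proof.* By (2.1) the equation reads $\Delta_{x',r}w+r^{-2}\varrho_\pm^{-1}(\varrho_\pm w_\theta)_\theta=0$. In the variable $\cos\theta$, the angular operator is the Jacobi operator with parameters $(\mp s,\pm s)$. Its eigenvalues are $j(j+1)$, $j\ge0$. Hence $\bar w$ is harmonic and $\Delta f\ge2f/r^2$.

In a half ball of radius $1/4$ about $(x_0',0)$, compare $f$ with the supersolution
$$16\big(|x'-x_0'|^2+2nr^{3/2}\big)+\delta/r,$$
and let $\delta\to0$. This gives $f(x_0',r)\le Cr^{3/2}$. Interior estimates at scale $r$ finish the proof. ∎

*Proof of Theorem 3.1.* Let $v$ be in the energy space. The function equal to $\bar v_\pm(x',|t|)$ for $\pm t>0$ belongs to $H^1$ across $t=0$. Since $\int\varrho_+=\int\varrho_-$, the energy of $v$ is a multiple of the Dirichlet integral of this function, plus the energies of $\tilde v_\pm$. The latter control $\int\omega_\pm\tilde v_\pm^2/r^2$. This gives the Poincaré inequality on half balls centered on $L$, and the existence of solutions.

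Suppose $F=0$ in $B_1$. Then the glued mean is harmonic. The functions $f$ of Lemma 3.2 are subharmonic, lie in $H^1$ and vanish at $r=0$, so they are locally bounded. Therefore
$$|\nabla(v_\pm-\ell_\pm)|\le C|X|^{1/2}\|\nabla v\|_{L^2(\omega)}\quad\text{in }B_{1/4},\qquad\ell_\pm=p\cdot x'\pm br,\tag{3.3}$$
with $|p|+|b|\le C\|\nabla v\|_{L^2(\omega)}$. Every such pair $\ell$ solves the homogeneous problem.

Now let $\|F\|=1$ and $\xi\in L\cap B_{5/2}$. Define $v_\pm^\xi=rf_\pm(\theta)$ by
$$f_\pm'=F^\xi_\pm\cdot e_\theta,\qquad\int_0^\pi(f_\pm-F_\pm^\xi\cdot e_r)\varrho_\pm\,d\theta=0.$$
By (2.1), $v^\xi$ solves (3.1) with datum $F^\xi$. So $v-v^\xi$ has a datum of size $|X-\xi|^\alpha$.

Let $\phi(R)$ be the least weighted quadratic mean of $\nabla(v-v^\xi-\ell)$ on $B_R(\xi)$, over all pairs $\ell$ as in (3.3). Compare $v-v^\xi$ with the homogeneous solution having the same values on $\partial^+B_R(\xi)$. By (3.3),
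$$\phi(\lambda R)\le C\lambda^{1/2}\phi(R)+C\lambda^{-n/2}R^\alpha .$$
Since $\alpha<1/2$, iteration gives a single bounded pair $\ell^\xi$ for which this mean is at most $CR^\alpha$ for all small $R$. The Poincaré inequality and Theorem A.1(iii) then give
$$|\nabla v-\nabla(v^\xi+\ell^\xi)|_X\le C|X-\xi|^\alpha\qquad\text{for small }|X-\xi|\le4r(X).$$
The gradient of $v^\xi+\ell^\xi$ depends only on $\theta$. Together with interior estimates away from $L$, this proves (3.2) for $\zeta\nabla v$. ∎

## 4. Improvement of flatness

In this section $\mathbf u=(u_+,u_-)$ has two components. For a pair which is positive in $\{z>0\}$ define
$$\tau_\pm=\tau_\pm[\mathbf u]=\pm\tfrac12\big(u_\pm^{1/s}-z^2u_\pm^{-1/s}\big),\qquad\text{so that}\quad u_\pm=U_\pm(\tau_\pm,z).$$
Multiplying $u_\pm$ by $e^{sb}$ changes $\tau_\pm$ into
$$\cosh b\;\tau_\pm\pm\sinh b\,\sqrt{\tau_\pm^2+z^2}.\tag{4.1}$$
We say that $\mathbf u$ is *$\varepsilon$-flat* in $B_\rho$ in the direction $e$ if $|\tau_\pm-x\cdot e|\le\varepsilon\rho$ in $B_\rho\cap\{z>0\}$.

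**Theorem 4.1** (Improvement of flatness). *There are $\rho,\varepsilon_0,C>0$ with the following property. Let $\mathbf u$ be a minimizer with $0\in\mathcal N(\mathbf u)$, which is $\varepsilon$-flat in $B_1$ in the direction $e_n$, with $\varepsilon\le\varepsilon_0$. Then $\lambda\mathbf u$ is $\rho^\alpha\varepsilon$-flat in $B_\rho$ in a direction $e$, where $|\lambda-1|+|e-e_n|\le C\varepsilon$.*

*Proof.* Take a sequence $\mathbf u^m$ with $\varepsilon=\varepsilon_m\to0$, and put $w_\pm^m=(\tau_\pm^m-x_n)/\varepsilon_m\in[-1,1]$. It suffices to prove the conclusion along a subsequence, with universal $\rho$ and $C$.

**Step 1: convergence away from $L$.** On compact subsets of $B_1\setminus L$, the functions $u_\pm^m$ and $U_\pm$ eventually satisfy the same boundary condition, and $(u_\pm^m-U_\pm)/\varepsilon_m$ is bounded. By interior estimates, along a subsequence these quotients converge to $w_\pm\partial_nU_\pm$, and $w_\pm^m\to w_\pm$ locally uniformly in $B_1\setminus L$. The limits solve $\operatorname{div}(\omega_\pm\nabla w_\pm)=0$, so Lemma 3.2 applies to them.

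Define $h_*(x',t)$ and $h^*(x',t)$ to be both equal to $\bar w_\pm(x',|t|)$ for $\pm t>0$. On $t=0$, let them be the lower and upper limits of $w_\pm^m(X)$, over both signs, as $m\to\infty$ and $X\to(x',0,0)$. They are lower and upper semicontinuous respectively, and harmonic for $t\ne0$.

**Step 2: $h_*$ is superharmonic.** Otherwise a smooth $\varphi$ with $\Delta\varphi>0$ touches $h_*$ strictly from below at some point of $\{t=0\}$. For small $\delta>0$, the function $h_*-\varphi-\delta|t|$ has a local minimum nearby, which again lies on $\{t=0\}$. Move this point to the origin.

Let $b_\pm=\pm\varphi_t(0)+\delta/2$, so that $b_++b_->0$. By Taylor's formula and Lemma 3.2 there is a quadratic polynomial $q(x')$, with $q(0)=h_*(0)$, having the following property. For every $K$ there is a half ball $\overline B_\sigma$ on which
$$w_\pm^m\ge\psi_\pm+|X|^2-o(1),\qquad\psi_\pm=q(x')+(b_\pm\pm Kx_n)r.\tag{4.2}$$
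Moreover, along a subsequence and for one of the signs, $w_\pm^m-\psi_\pm\to0$ at some points $X_m\to0$.

Let $d(x)$ be the signed distance from $\{x_n+\varepsilon q(x')=0\}$, positive above it. Then $d=x_n+\varepsilon q+O(\varepsilon^2)$ and $|\Delta d|\le C(q)\varepsilon$. Set
$$V_\pm=\big(1+s\varepsilon(Kd\pm b_\pm)\big)U_\pm(d,z).$$
By (4.1), $\tau_\pm[V]=x_n+\varepsilon\psi_\pm+O(\varepsilon^2)$. Since $\partial_tU_\pm=\pm sU_\pm/\sqrt{t^2+z^2}$, a direct computation gives
$$L_aV_\pm=\partial_tU_\pm(d,z)\,\big[2sK\varepsilon+(1+O(\varepsilon))\Delta d\big].$$
Fix $K$ large depending on $q$. Then $L_aV_+>0>L_aV_-$ for small $\varepsilon$, and $V_\pm$ satisfies the Neumann condition where its trace is positive.

Let $V^\kappa=V(\cdot+\kappa e_n)$, and let $\kappa$ be the largest number in $[-\varepsilon,\varepsilon]$ such that $\tau_\pm[V^\kappa]\le\tau_\pm^m$ in $\overline B_\sigma$. These inequalities say that
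$$V_+^\kappa\le u_+^m,\qquad V_-^\kappa\ge u_-^m.\tag{4.3}$$
By (4.2) and the choice of $X_m$, we have $\kappa=o(\varepsilon)$, and (4.3) persists outside $B_{\sigma/2}$ if $\kappa$ is slightly increased.

Let $D_\kappa=\{x\in\overline{\mathcal B}_\sigma:d(x+\kappa e_n)\ge0\}$. Suppose $u_+^m>0$ on $D_\kappa$. Then the same holds on $D_{\kappa'}$ for some $\kappa'>\kappa$. There $u_+^m$ satisfies the Neumann condition and $u_-^m=0$. Since $u_-^m$ is a subsolution, the comparison principle gives (4.3) with $\kappa'$, a contradiction.

So $u_+^m(y,0)=0$ at some $y\in D_\kappa$, which must lie in $\mathcal B_\sigma$. By (4.3), $d(y+\kappa e_n)=0$, $y\in\mathcal N(\mathbf u^m)$, and $H(y,r)\ge cr^{2s}$. Hence $N(y,0^+)=s$, and $r^{-s}\mathbf u^m(y+r\,\cdot)$ subconverges to a flat profile as $r\to0$. By (4.3) its direction is $\nabla d(y+\kappa e_n)$ and its amplitude $c$ satisfies
$$1+s\varepsilon b_+\le c\le1-s\varepsilon b_- .$$
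This contradicts $b_++b_->0$.

**Step 3: conclusion.** By symmetry $h^*$ is subharmonic. Since $h_*=h^*$ a.e., the mean value inequalities give $h^*\le h_*$ everywhere. So both equal a harmonic function $h$, and $w_\pm^m\to w_\pm$ uniformly in $B_{1/2}$.

We have $\pm\tau_\pm^m\le\frac12(u_\pm^m)^{1/s}$ and $\mathbf u^m(0)=0$, so $h(0)=0$. By Lemma 3.2,
$$|w_\pm-p\cdot x'\mp br|\le C|X|^{3/2},\qquad|p|+|b|\le C.$$
By (4.1), the pair $e^{-s\varepsilon b}\mathbf u^m$ satisfies $|\tau_\pm-x_n-\varepsilon p\cdot x'|\le C\varepsilon\rho^{3/2}+o(\varepsilon)$ in $B_\rho$. Choose $\rho$ with $C\rho^{3/2}\le\frac12\rho^{1+\alpha}$. ∎

## 5. Analyticity of flat free boundaries

*Proof of Theorem 1.5.* Let $\varepsilon>0$ be a small constant, fixed below, and write $u_+=u_1$, $u_-=u_2$.

**Step 1: flatness.** If $\bar\varepsilon$ is small, Lemma 2.4 shows that the other traces vanish in $\mathcal B_{7/8}$. So $(u_+,u_-)$ is a minimizer there, with the same nodal set.

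We claim that $|\tau_\pm-x_n|\le\varepsilon$ in $B_{3/4}$ if $\bar\varepsilon$ is small. Fix $\delta>0$ and let $\bar\varepsilon\to0$. On $\{r\ge\delta\}$, interior estimates give $\tau_\pm\to x_n$ uniformly. On $\{r\le\delta\}$ we eventually have
$$c\,\delta^{-s}z^{2s}\le u_\pm\le C\delta^s .$$
The lower bound follows by comparing, in $B_{2\delta}(\xi)$ for $\xi\in L$, with the Dirichlet solution having the same values on the spherical face. Thus $|\tau_\pm|\le C\delta$ on $\{r\le\delta\}$, and the claim follows.

**Step 2: hodograph variables.** Iterate Theorem 4.1 at each $y\in\mathcal N(\mathbf u)\cap\mathcal B_{2/3}$. We obtain a flat profile $P^y$ centered at $y$, whose amplitude and direction are within $C\varepsilon$ of $1$ and $e_n$, such that
$$|\tau_\pm-\tau_\pm[P^y]|\le C\varepsilon|X-y|^{1+\alpha}.\tag{5.1}$$
In particular $y\in\Sigma_{\mathbf u}$. Comparing (5.1) at two points shows that the amplitude and direction are $C^\alpha$ in $y$. So the nodal set is a $C^{1,\alpha}$ graph $x_n=g(x')$ separating the two phases.

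Apply interior estimates to $u_\pm-P_\pm^y$, divided by $z^{2s}$ on the Dirichlet side. They show that (5.1) may be differentiated twice in any region $|X-y|\le C\operatorname{dist}(X,\mathcal N(\mathbf u))$, losing one power of $|X-y|$ each time. Hence the maps $X\mapsto(x',\tau_\pm,z)$ are bi-Lipschitz. Writing their inverses as $X+w_\pm(X)e_n$, we have
$$u_\pm(X+w_\pm e_n)=U_\pm(X),\qquad w_+=w_-=g\ \text{ on }L.$$

By (4.1), the function $w_\pm^y$ associated in the same way with $P^y$ is an affine function of $x$ plus a multiple of $r$. Its gradient therefore depends only on $\theta$. For $\xi\in L$ and $y=(\xi',g(\xi'))$, the differentiated form of (5.1) gives
$$|\nabla w-\nabla w^y|_X\le C\varepsilon|X-\xi|^\alpha\qquad\text{when }|X-\xi|\le4r(X).$$
Translate a given nodal point to the origin and dilate by a fixed factor. We may then assume that $w$ is defined in $B_3$ and that $\|\zeta\nabla w\|_{\mathcal Y}\le C\varepsilon$.

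Let $\varphi$ be a compactly supported Lipschitz pair with $\varphi_+=\varphi_-$ on $L$. For small $t$, the pair $w+t\varphi$ parametrizes a segregated competitor. We compute its energy by (2.2). The linear terms in $\varphi$ cancel by (2.3), so minimality gives
$$\sum_\pm\int\omega_\pm\,\mathcal F(\nabla w_\pm)\cdot\nabla\varphi_\pm=0,\qquad\mathcal F(p)=\frac12D_p\Big(\frac{p\cdot p}{1+p_n}\Big)=p+O(|p|^2).\tag{5.2}$$

**Step 3: analyticity.** Take $\chi\in C_c^\infty(B_1)$ equal to $1$ near the origin. For small $\lambda\in\mathbb R^{n-1}\times\{0\}$ let
$$\Phi_\lambda(X)=X+\chi(X)\lambda,\qquad J=D\Phi_\lambda .$$
This map preserves $r$ and $\theta$. So it preserves the weights, and composition with it is bounded on $\mathcal Y$. The pair $w\circ\Phi_\lambda$ satisfies (5.2) with $\mathcal F$ replaced by
$$\mathcal F_\lambda(X,p)=(\det J)\,J^{-1}\mathcal F(J^{-T}p).$$
The difference $w\circ\Phi_\lambda-w$ is supported in $B_1$. Subtracting the two equations, we find that its gradient $G_\lambda$ satisfies $\|G_\lambda\|_{\mathcal Y}\le C\varepsilon$ and
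$$G_\lambda=T\mathcal R(\lambda,G_\lambda),\qquad\mathcal R(\lambda,G)=G-\mathcal F_\lambda(\cdot,\zeta\nabla w+G)+\mathcal F(\zeta\nabla w).$$

The function $\mathcal F_\lambda$ is rational in $\lambda$, $\nabla\chi$ and $p$, and $\mathcal Y$ is a Banach algebra. Hence $\mathcal R$ is holomorphic on a fixed ball of $\mathbb C^{n-1}\times\mathcal Y^{n+1}$. Moreover
$$\mathcal R(0,0)=0,\qquad\|D_G\mathcal R\|\le C(|\lambda|+\varepsilon+\|G\|).$$
By Theorem 3.1, for small $\varepsilon$ and $|\lambda|$ the map $T\mathcal R(\lambda,\cdot)$ is a contraction of a ball of universal radius. Its fixed point is holomorphic in $\lambda$. If $\varepsilon$ is small, this fixed point equals $G_\lambda$ for real $\lambda$.

Finally, the limit at the origin of the $x'$-components of $G_\lambda$ is a bounded linear function of $G_\lambda$, and it equals $\nabla g(\lambda)-\nabla g(0)$. So $g$ is analytic. ∎

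## 6. Homogeneous profiles in the plane

Let $n=2$, and let $\mathbf u$ be a minimizer, homogeneous of positive degree $\nu$ and not flat. Put $\gamma=\nu-s$. By Lemma 2.3, $0<\gamma<s$, and every nodal point other than the origin is regular. By Theorem 1.5, $\mathcal N(\mathbf u)$ is a finite union of rays.

For a nontrivial component $v$, we call *edges* the rays bounding $\{v(\cdot,0)>0\}$. We set
$$W=\nabla_xv,\qquad w=|W|,\qquad\langle F\rangle=\int_{\partial^+B_1}z^aF,$$
$$E(v)=\langle w^2\rangle>0,\qquad J(v)=\langle|\nabla W|^2-|\nabla w|^2\rangle.$$

Near an edge, let $t$ be the coordinate normal to it in $\mathbb R^2$, positive where $v(\cdot,0)>0$, and let $r=\sqrt{t^2+z^2}$. Then (5.1) and interior estimates give the following fact.

**(E)** The rescalings of $v$ at a point of the edge converge to $cU_+(t,z)$, $c>0$, smoothly away from the edge. On the Dirichlet side this holds after division by $z^{2s}$.

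Theorem 1.6 follows by combining an upper bound and a lower bound for $J$.

### 6.1. The stability inequality

**Lemma 6.1.** *If $\mathbf u$ is bipartite, then $\sum J(u_i)\le\gamma^2\sum E(u_i)$, the sums running over the nontrivial components.*

*Proof.* Let $\eta=\eta(|X|)$ with $\eta\in C_c^\infty(0,\infty)$. Fix a component $v$, with sign $\sigma$.

Near an edge, Euler's identity expresses the derivative $v_\parallel$ along the edge as $(\nu v-tv_t-zv_z)/x_\parallel$. By (E), on the support of $\eta$ the ratio $v_\parallel/v_t$ is $O(r)$ and has bounded gradient. So $q=w/v_t$ satisfies $q=1+O(r^2)$ and $\nabla q=O(r)$.

For each edge choose a smooth, even, $0$-homogeneous cutoff $\chi_p$ equal to $1$ near it, with small disjoint supports. Let $e_p=\nabla t$, $f_p=\chi_p\eta q$ and $\chi=\sum\chi_p$. Define
$$v^\varepsilon\Big(X-\varepsilon\sigma\sum_pf_pe_p\Big)=v(X),\qquad\psi=(1-\chi)\eta w,$$
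and replace $v$ by $|v^\varepsilon+\varepsilon\sigma\psi|$.

The two components adjacent to a ray have opposite $\sigma$ and opposite $e_p$, so they displace the ray in the same way. The trace of $\psi$ has compact support in $\{v(\cdot,0)>0\}$. We therefore obtain a segregated competitor for small $\varepsilon$ of either sign.

On the support of $\psi$ we have $\partial_\varepsilon v^\varepsilon|_{\varepsilon=0}=\sigma\chi\eta w$. By (2.2), the coefficient of $\varepsilon^2$ in the energy of the new component is
$$\mathcal Q(v)=\sum_p\int z^av_t^2|\nabla f_p|^2+\int z^a\big(|\nabla(\eta w)|^2-|\nabla(\chi\eta w)|^2\big).$$
Minimality gives $\sum_i\mathcal Q(u_i)\ge0$.

Remove the tubes $\{r<\delta\}$ around the edges, and let $\mathbf n$ be the outer normal of what remains. Since $L_aW=0$ and $\sum f_pv_t=\chi\eta w$, integration by parts gives
$$\sum_p\int z^av_t^2|\nabla f_p|^2=\int z^a|\nabla(\chi\eta w)|^2-\int_{r=\delta}z^a\eta^2w^2\,\partial_{\mathbf n}\log v_t,$$
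$$\int z^a|\nabla(\eta w)|^2=\int z^a\Big[w^2|\nabla\eta|^2-\eta^2\big(|\nabla W|^2-|\nabla w|^2\big)\Big]+\int_{r=\delta}z^a\eta^2w^2\,\partial_{\mathbf n}\log w.$$
There are no contributions from $\{z=0\}$, under either boundary condition. The two boundary terms add up to $\int_{r=\delta}z^a\eta^2w^2\partial_{\mathbf n}\log q=O(\delta)$.

Letting $\delta\to0$ and using homogeneity, we get
$$\sum_iJ(u_i)\int_0^\infty\eta^2R^{2\gamma-1}\,dR\le\sum_iE(u_i)\int_0^\infty(\eta')^2R^{2\gamma+1}\,dR .$$
The infimum of the ratio of the second integral to the first is Hardy's constant $\gamma^2$. ∎

### 6.2. A gradient bound

The next inequality is an equality for $U_\pm$.

**Lemma 6.2.** *Every component satisfies $z|\nabla v|^2\le2s\,v\,v_z$ in $\{z>0\}$.*

*Proof.* Let $P_1=v_z/z$ and $P_2=2sv-zv_z$. We must show that $w^2\le P_1P_2$. Differentiating $L_av=0$ gives
$$L_{-a}(z^av_z)=0,\qquad L_{a+2}P_1=0,\qquad L_{a-2}P_2=0 .$$

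**Step 1: $P_1$ and $P_2$ are positive.** (The positivity of $P_1$ is related to the superharmonicity observed in [TTV1].) The functions $z^av_z$ and $P_2$ are homogeneous of degrees $\nu-2s$ and $\nu$. On the half sphere each solves an equation
$$\Delta_{S^2}f+b\,\nabla_{S^2}\log z\cdot\nabla_{S^2}f+\nu(\nu-2s)f=0,$$
whose zeroth order coefficient is negative. Both have nonnegative limits on the Neumann and Dirichlet arcs, and both are positive near the edges by (E). The strong maximum principle gives $P_1,P_2>0$.

**Step 2: a differential inequality.** Put $\Phi=\sqrt{P_1P_2}$ and $\mathcal L=L_{a+2}$. Where $w>0$,
$$\frac{\mathcal Lw}w\ge\frac{2w_z}{zw},\qquad\frac{\mathcal L\Phi}\Phi=\frac{2\partial_zP_2}{zP_2}-\Big|\frac12\nabla\log\frac{P_1}{P_2}\Big|^2 .$$
Define $c\in(-1,1)$ by $zv_z=sv(1-c)$. Then $P_2=sv(1+c)$ and $z\Phi=sv\sqrt{1-c^2}$. With $e=W/w$, let
$$\xi_1=\frac{z\,\partial_ec}{1-c^2},\qquad\xi_2=\frac{z\,\partial_zc}{1-c^2}.$$
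Using $zW_z=\nabla_x\big(sv(1-c)\big)$ for the first identity, we find
$$\frac{zw_z}w=s(1-c)-\xi_1\sqrt{1-c^2}\,\frac\Phi w,\qquad\frac{z\,\partial_zP_2}{P_2}=(1-c)(s+\xi_2),$$
$$z^2\Big|\frac12\nabla\log\frac{P_1}{P_2}\Big|^2\ge\xi_1^2+(1+\xi_2)^2 .$$
Adding these and completing squares,
$$z^2\Big(\frac{\mathcal Lw}w-\frac{\mathcal L\Phi}\Phi\Big)\ge(\xi_2+c)^2+\Big(\xi_1-\sqrt{1-c^2}\,\frac\Phi w\Big)^2+(1-c^2)\Big(1-\frac{\Phi^2}{w^2}\Big).$$
So the $0$-homogeneous function $h=w/\Phi$ satisfies
$$\operatorname{div}(z^{a+2}\Phi^2\nabla h)>0\qquad\text{on }\{h>1\}.\tag{6.1}$$

**Step 3: conclusion.** By (E), $h\to1$ at the edges. Suppose $1<\kappa<\sup h$. Multiply (6.1) by $\min\{(h-\kappa)_+,1\}$ and integrate over $\partial^+B_1\cap\{z>\delta\}$. The result is positive and nondecreasing as $\delta\downarrow0$, for small $\delta$.

The support of the test function stays away from the edges. On it $\Phi\le w\le C$ and $|\nabla w|\le C/z$. Also $|\nabla\Phi|\le C\Phi/z$, because $P_1$ and $P_2$ are positive solutions. After integrating by parts, the integral is therefore at most
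$$\int_{\{z=\delta,\ h>\kappa\}}z^{a+2}\big(\Phi|\nabla w|+w|\nabla\Phi|\big)\le C\delta^{a+1}.$$
This tends to zero, a contradiction. ∎

### 6.3. Proof of Theorem 1.6

We show that $J(v)>\gamma^2E(v)$ for every nontrivial component. For bipartite $\mathbf u$ this contradicts Lemma 6.1.

Let $(\rho,\phi)$ be polar coordinates in $\mathbb R^2$, and set $\beta=1+\gamma$, $E=E(v)$,
$$I=\langle v^2\rangle,\qquad Z=\langle zvv_z\rangle,\qquad G=\langle z^2|\nabla v|^2\rangle,\qquad\Theta=\langle v_\phi^2\rangle.$$
From $\int z^a\nabla v\cdot\nabla(v\varphi)=0$ we get $\langle|\nabla v|^2\rangle=2\beta\nu I$.

For a vector field $V$ homogeneous of degree $l$, the divergence theorem gives
$$\langle z^{-a}\operatorname{div}(z^aV)\rangle=(l+2+a)\langle V\cdot X\rangle,\tag{6.2}$$
provided the flux through the circle $\partial^+B_1\cap\{z=\delta\}$ tends to zero along a sequence $\delta\to0$. For each field used below this flux is at most $C\delta\int_{z=\delta}z^a(v^2+|\nabla v|^2)$, so the condition holds.

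With $V=z^2v\nabla v$ and $V=zv^2e_z$, formula (6.2) gives
$$G+2Z=(2\beta+2)\nu\langle z^2v^2\rangle,\qquad2(1-s)I+2Z=(2\beta+2)\langle z^2v^2\rangle.$$
Hence
$$G=2(\nu-1)Z+2\nu(1-s)I.\tag{6.3}$$
With $V=zv_z\nabla v-\frac12z|\nabla v|^2e_z$ it gives
$$\langle v_z^2\rangle-(1-s)\langle|\nabla v|^2\rangle=2\beta\big(\nu Z-\tfrac12G\big).$$
By (6.3) this means $\langle v_z^2\rangle=2\beta Z$, and so
$$E=2\beta(\nu I-Z).\tag{6.4}$$
On the half sphere $v_\phi^2=(1-z^2)w^2-(\nu v-zv_z)^2$. Thus $\Theta=E-G-\nu^2I+2\nu Z$. Combining this with (6.3) and (6.4), and then using Lemma 6.2, we obtain
$$2\Theta-E=2sZ-G\ge0.\tag{6.5}$$

Let $M=-\langle W\wedge\partial_\phi W\rangle$. In polar coordinates,
$$W\wedge\partial_\phi W=w^2+\rho^{-1}(v_\rho v_{\phi\phi}-v_\phi v_{\rho\phi}).$$
Integrate by parts in $\phi$, and apply (6.2) with $V=v_\phi^2\,x/\rho^2$. By (6.5),
$$M=\langle\rho^{-1}\partial_\rho(v_\phi^2)\rangle-E=2\beta\Theta-E\ge\gamma E>0.$$
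On the other hand, where $w>0$,
$$|\nabla W|^2-|\nabla w|^2=\frac{|W\wedge\nabla W|^2}{w^2}\ge\frac{(W\wedge\partial_\phi W)^2}{\rho^2w^2}.$$
The Cauchy–Schwarz inequality gives $M^2\le J(v)\langle\rho^2w^2\rangle$, and $\langle\rho^2w^2\rangle<E$. Therefore $J(v)>\gamma^2E$. ∎

## 7. Structure of the nodal set

At a point of $\Sigma_{\mathbf u}$ the blow-ups are flat, so Theorem 1.5 proves statement (1) of Theorem 1.3. It also shows that, along converging sequences of minimizers, limits of singular points are singular, and that being bipartite with given signs passes to the limit.

Let $d=n-2$ in general, and $d=n-3$ if $\mathbf u$ is bipartite. We shall use only the following property of the entire minimizers obtained from $\mathbf u$ by repeated rescaling and passage to the limit.

**(R)** If such a minimizer is homogeneous and singular at the origin, its spine has dimension at most $d$.

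For $d=n-2$ this is Lemma 2.3. In the bipartite case, suppose the spine has dimension $n-2$. Then the planar cross section is a minimizer. Indeed, if $n\ge3$, a better planar competitor could be used over a ball of radius $R$ in the spine and glued by (2.5), gaining $cR^{n-2}$ at a cost $CR^{n-3}$. Theorem 1.6 now gives (R).

If $d<0$, then (R) shows that $S_{\mathbf u}=\emptyset$. If $d=0$, singular points cannot accumulate. Otherwise some blow-up would have a singular point other than the origin, and a further blow-up there would violate (R). From now on $d\ge1$.

### 7.1. Measure bounds and rectifiability

Fix a compact $K\subset\mathcal B_1$ and put $S_K=S_{\mathbf u}\cap K$. Let $\Lambda_0$ bound $N(x,r)$ for $x\in K$ and small $r$. Constants may now depend on $\mathbf u$ and $K$. Set
$$\mathcal D(y,r)=N(y,8r)-N(y,r).$$

**Lemma 7.1.** *There are $\delta_1,C>0$ such that, if $x\in S_K$, $r$ is small and $\mathcal D(x,r)\le\delta_1$, then some affine $d$-plane $V$ satisfies*
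$$\operatorname{dist}(y,V)^2\le Cr^2\,\mathcal D(y,r)\qquad\text{for all }y\in S_K\cap\mathcal B_r(x).$$

*Proof.* Rescale so that $x=0$, $r=1$ and $H(0,1)=1$. In $L^2(B_4\setminus B_2,z^a)$, formula (2.4) gives
$$\|(X-y)\cdot\nabla\mathbf u-N(y,1)\mathbf u\|^2\le C\mathcal D(y,1).$$
Let $\Pi$ be the orthogonal projection onto $\mathbf u^\perp$, and let $Ae=\Pi\partial_e\mathbf u$ for $e\in\mathbb R^n$. Choose $y_0$ so that $Ay_0$ is the projection of $\Pi(X\cdot\nabla\mathbf u)$ onto the range of $A$. Then $\|A(y-y_0)\|^2\le C\mathcal D(y,1)$. So it suffices to show that all but $d$ singular values of $A$ are bounded below by a positive constant.

If this fails as $\delta_1,r\to0$, we obtain a homogeneous limit, singular at the origin, with $\partial_e\mathbf u=c(e)\mathbf u$ for all $e$ in a space of dimension $d+1$. The two sides have different degrees of homogeneity, so $\partial_e\mathbf u=0$. This contradicts (R). ∎

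**Lemma 7.2.** *For all $\rho,\delta\in(0,1)$ there is $\eta\in(0,\rho)$ such that the following holds for small $r$. Let $\Lambda\le\Lambda_0$, and let $x\in S_K$ satisfy $N(x,\rho r)\le\Lambda-\delta$. Then the points $y\in S_K\cap\mathcal B_r(x)$ with*
$$\Lambda-\eta\le N(y,\eta r)\le N(y,8r)\le\Lambda$$
*lie within distance $\rho r$ of an affine $(d-1)$-plane.*

*Proof.* Otherwise we can choose $d+1$ such points, each at distance at least $\rho r$ from the affine span of the previous ones. Let $\eta,r\to0$ and rescale about $x$. The limit is homogeneous of degree $\Lambda=\lim\Lambda_m$ about every point of a $d$-plane $V$, and its origin is singular. If $0\notin V$, a blow-up at the origin has $d+1$ directions of invariance, contrary to (R). So $0\in V$ and $N(0,\rho)=\Lambda$, a contradiction. ∎

**Lemma 7.3.** *There are $\delta,C_0>0$ such that the following holds for small $r$. Let $\mathcal B_{r_j}(x_j)$ be finitely many disjoint balls, with $r_j\le r$ and with centers in $S_K$ at mutual distance at most $r$. If $N(x_j,r)-N(x_j,r_j)\le\delta$ for all $j$, then $\sum r_j^d\le C_0r^d$.*

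*Proof.* Let $\mu_t=\sum_{r_j\le t}r_j^d\delta_{x_j}$, and let $D$ be the constant of Theorem A.2. It suffices to prove that
$$\mu_t(\mathcal B_t(y))\le Dt^d\qquad\text{for all }y\text{ and all }t\le r/16 .$$
This is clear for $t<\min r_j$. Assume it for all radii up to $t/2$. By covering and disjointness, $\mu_{t'}(\mathcal B_{t'}(y'))\le CD(t')^d$ for all $y'$ and all $t'\le4t$.

Let $\mu$ be the restriction of $\mu_t$ to $\mathcal B_t(y)$, and let $t'\le2t$. If $t'\le r_j$, then $\beta_\mu(x_j,t')=0$. If $t'>r_j$, every center in $\mathcal B_{t'}(x_j)$ has radius at most $t'$. For $\delta\le\delta_1$, Lemma 7.1 then gives
$$\beta_\mu(x_j,t')^2\le C(t')^{-d}\int_{\mathcal B_{t'}(x_j)}\mathcal D(\cdot,t')\,d\mu_{t'} .$$
By Fubini's theorem, for every ball $\mathcal B_R(y')$ with $R\le2t$,
$$\int_{\mathcal B_R(y')}\int_0^R\beta_\mu^2\,\frac{dt'}{t'}\,d\mu\le CD\sum_{x_l\in\mathcal B_{2R}(y'),\ r_l\le R}r_l^d\int_{r_l}^R\mathcal D(x_l,t')\frac{dt'}{t'}\le CD^2\delta R^d .$$
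Choose $\delta$ with $CD^2\delta\le1$. Theorem A.2 then proves the bound at radius $t$. ∎

*Proof of Theorem 1.3 (2) and (3).* Take $\delta$ from Lemma 7.3. Let $\rho\le1/5$ be fixed below, take $\eta$ from Lemma 7.2, and let $r_*$ be so small that the three lemmas apply for $r\le r_*$.

Fix $\tau\in(0,r_*)$, and let $\#A$ be the least number of balls of radius $\tau$ covering $A$. Let $m(\Lambda)$ be the supremum of $(\tau/r)^d\#A$ over all $r\in[\tau,r_*]$ and all $A\subset S_K$ with $\operatorname{diam}A<r$ and $N(\cdot,8r)\le\Lambda$ on $A$. It is finite, and it vanishes for $\Lambda<s$.

Take such $A$ and $r$. For $y\in A$, let $r_y$ be the largest $t\in[\tau,r]$ with $N(y,\rho t)\le\Lambda-\delta$, and let $r_y=\tau$ if there is none. By Vitali's lemma, $A$ is covered by finitely many balls $\mathcal B_{r_j}(x_j)$, with $r_j=r_{x_j}$, such that the balls $\mathcal B_{r_j/5}(x_j)$ are disjoint. Boundedly many of them have $r_j=r$, and the others satisfy $N(x_j,r_j/5)\ge\Lambda-\delta$. By Lemma 7.3,
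$$\sum r_j^d\le C_1r^d,$$
with $C_1$ independent of $\rho$.

If $\eta r_j<8\tau$, then $\#\mathcal B_{r_j}(x_j)\le C_\eta$. Otherwise $r_j>\tau$, so Lemma 7.2 applies at $x_j$ with radius $r_j$. The points of $A\cap\mathcal B_{r_j}(x_j)$ with $N(y,\eta r_j)\ge\Lambda-\eta$ then split into $C\rho^{1-d}$ sets of diameter less than $\rho r_j$. The remaining points split into $C_\eta$ sets of diameter less than $\eta r_j/8$. Summing over $j$,
$$m(\Lambda)\le C_1\big(C_\eta+C\rho\,m(\Lambda)+C_\eta\,m(\Lambda-\eta)\big).$$
Choose $\rho$ with $C_1C\rho\le1/2$. After finitely many iterations we get $m(\Lambda_0)\le C$, with $C$ independent of $\tau$. This proves the volume estimate, and also that $\mathcal H^d(S_K\cap\mathcal B_r(x))\le Cr^d$.

For large $j$ let
$$A_j=\{x\in S_K:N(x,8/j)-N(x,0^+)\le\delta_1\},$$
and let $\mu$ be the restriction of $\mathcal H^d$ to $A_j$. These sets exhaust $S_K$. By Lemma 7.1 and Fubini's theorem,
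$$\int\int_0^{1/j}\beta_\mu^2\,\frac{dt}t\,d\mu\le C\int\int_0^{1/j}\mathcal D(y,t)\,\frac{dt}t\,d\mu(y)<\infty .$$
By Theorem A.3 each $A_j$ is rectifiable. ∎

### 7.2. Existence of singular points

*Proof of Theorem 1.3 (4).* It suffices to find a singular point when $n=2$ and $k=3$. A blow-up there is singular exactly at the origin. It remains a minimizer after adding zero components and, by Fubini's theorem, after adding $n-2$ dummy variables.

Divide $\partial\mathcal B_1\subset\mathbb R^2$ into three equal closed arcs $\Gamma_1,\Gamma_2,\Gamma_3$. Choose smooth functions $0\le\chi_i\le1$ such that $\chi_i=0$ near $\Gamma_i$, and such that near every point of the circle some $\chi_j$ equals $1$. Let $\mathbf u^h$ minimize the energy among segregated vectors in $\mathcal B_2\times(0,h)$, with data $\chi_i(x)z/h$ on the top and lateral faces. It exists by the direct method, and $0\le u_i^h\le1$.

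We claim that, for small $h$, the trace of $u_i^h$ vanishes near $\Gamma_i$. Otherwise there are $h_m\to0$ and $x_m\to x\in\Gamma_i$ with $u_i^{h_m}(x_m,0)>0$. The functions $\mathbf u^{h_m}(x_m+h_mX)$ subconverge to a bounded minimizer in the slab $\{0\le z<1\}$, one of whose components equals $1$ on $\{z=1\}$. Its $i$-th component is a bounded subsolution vanishing on $\{z=1\}$. Comparison with the supersolutions $\varepsilon(|x|^2+C(1-z^2))$ shows that this component is zero. This contradicts Lemma 2.4.

Since the nodal set has measure zero, the closed sets $F_i=\overline{\{u_i^h(\cdot,0)>0\}}$ cover $\overline{\mathcal B}_1$. By the claim, $F_i\cap\Gamma_i=\emptyset$. Regard the disc as a triangle with sides $\Gamma_i$. The Knaster–Kuratowski–Mazurkiewicz lemma gives a point of $F_1\cap F_2\cap F_3$. By statement (1), this point is singular. ∎

## Appendix A

**Theorem A.1** (Interior estimates).

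(i) [FKS] *Nonnegative subsolutions of $\operatorname{div}(|z|^a\nabla v)=0$ are locally bounded in terms of their $L^2(|z|^a)$ norm. Nonnegative solutions satisfy Harnack's inequality.*

(ii) [STV, TTV2] *Let $L_av=0$ in $B_1$. Under the Neumann condition the even extension of $v$ is smooth. Under the Dirichlet condition the even extension of $v/z^{2s}$ is smooth, and it is positive if $v\ge0$ and $v\not\equiv0$. In both cases each derivative is bounded in $B_{1/2}$ by a multiple of $\|v\|_{L^2(B_1,z^a)}$.*

(iii) [TTV2, Theorem 1.1] *Let $\omega$ be $z^b$ times a smooth positive function, with $b>-1$. Energy solutions of $\operatorname{div}(\omega(\nabla v-F))=0$ in $B_1$, with the natural condition on $\{z=0\}$, satisfy*
$$\|v\|_{C^{1,\alpha}(B_{1/2})}\le C\big(\|v\|_{L^2(B_1,\omega)}+\|F\|_{C^\alpha(B_1)}\big).$$

For a measure $\mu$ on $\mathbb R^n$ and $1\le d<n$, let
$$\beta_\mu(x,t)^2=\inf_V\,t^{-d-2}\int_{\mathcal B_t(x)}\operatorname{dist}(y,V)^2\,d\mu(y),$$
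where $V$ ranges over affine $d$-planes.

**Theorem A.2** ([NV, Theorem 3.4], in the form of [Mi, Theorem 1.1]). *Let $\mathcal B_{r_j}(x_j)\subset\mathcal B_2$ be disjoint balls and $\mu=\sum r_j^d\delta_{x_j}$. Suppose that $\int_{\mathcal B_R(y)}\int_0^R\beta_\mu^2\frac{dt}t\,d\mu\le R^d$ for every $\mathcal B_R(y)\subset\mathcal B_2$. Then $\mu(\mathcal B_1)\le D(n)$.*

**Theorem A.3** ([AT]). *Let $A$ be a Borel set with $\mathcal H^d(A)<\infty$, and let $\mu$ be the restriction of $\mathcal H^d$ to $A$. If $\int_0^1\beta_\mu(x,t)^2\frac{dt}t<\infty$ for $\mu$-a.e. $x$, then $A$ is $d$-rectifiable.*
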